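# The F-conjecture fails in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic $p>0$. For all large $g+n$ we find a divisor class on $\overline M_{g,n}$ that is ample over $\mathbb C$ but not nef over $k$. Thus the F-conjecture is false over $k$, and the ample cone depends on the characteristic. If $g=0$ or $p\neq2$, we also show that the nef cone over $k$ is not polyhedral and that some nef line bundle is not semiample.

## 1. Introduction

The one-dimensional boundary strata of $\overline M_{g,n}$ are called *F-curves*. The *F-conjecture* [KM], [GKM, Conjecture 0.2] says that a divisor is nef if it is nonnegative on all F-curves. It would answer Mumford's question of which divisors are ample, and it implies that the nef cone is polyhedral.

Keel and McKernan [KM] proved it for $\overline M_{0,n}$ with $n\le7$. Gibney, Keel and Morrison [GKM] reduced it to genus zero in characteristic $\neq2$. Fedorchuk and Mellit [FM] proved it for $\overline M_{0,8}$ and, in characteristic $\ne2$, for $\overline M_g$ with $g\le44$.

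In the negative direction, Pixton [Pi] found a nef divisor on $\overline M_{0,12}$ that is not an effective sum of boundary divisors. Castravet and Tevelev [CT] constructed rigid curves as candidate counterexamples, but found their classes to be sums of F-curves. The *effective* cone of $\overline M_{0,n}$ is known to depend on the characteristic [DJ]. To my knowledge, the F-conjecture was open in every characteristic.

A second conjecture says that in positive characteristic every nef line bundle on $\overline M_{g,n}$ is semiample [Ke2, Conjecture 0.6], [Ch, §12.2]. It holds for the $\psi$-classes [Ke1] and for Choi's semigroup kappa classes [Ch]. The known nef, non-semiample classes [Ke1], [Ch] are all in characteristic zero.

We disprove both conjectures in every positive characteristic.

**Theorem A.** *Let $k$ be algebraically closed of characteristic $p>0$. There is $n_0(p)$ such that the following hold whenever $g+n\geq n_0(p)$.*

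*(a) Some integral combination of $\lambda$, the $\psi_i$ and the boundary classes on $\overline M_{g,n}$ is ample over $\mathbb C$ and not nef over $k$. It is positive on all F-curves, so the F-conjecture is false over $k$.*

*If $g=0$ or $p\neq2$, then also:*

*(b) The nef cone of $\overline M_{g,n}$ over $k$ is not polyhedral.*

*(c) Some nef line bundle on $\overline M_{g,n}$ over $k$ is not semiample.*

This includes $\overline M_{0,n}$ for large $n$ and $\overline M_g$ for large $g$. The F-conjecture in characteristic zero remains open. By (a), it has no characteristic-free proof.

The basic counterexample is explicit. Let $q$ be a power of $p$, and put

$$N=\{\infty\}\cup\{f_2/f_1:\ f_i\in\mathbb F_q[t],\ \deg f_i\le i,\ f_1\neq0\}\subset\mathbb P^1(\mathbb F_q(t)).$$

These $q^4+1$ moving points define a curve $\gamma:\mathbb P^1_k\to\overline M_{0,N}$.

**Theorem B.** *There is an absolute constant $q_0$ such that, for $q\ge q_0$, the class of $\gamma$ is not a nonnegative combination of F-curves. It is not even a nonnegative combination of curves lying in boundary strata of dimension less than $q^2-2$.*

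Parts (b) and (c) of Theorem A come from an extension theorem.

**Theorem C.** *Let $q\geq q_0$, and let $X$ be the blow-up of $\mathbb P^2_k$ at all its $\mathbb F_q$-points. There are a birational morphism $\pi:\widetilde X\to X$ from a smooth projective surface and a morphism $\iota:\widetilde X\to\overline M_{0,n}$, for some $n$, with the following property. For every nef $\mathbb Q$-divisor $A$ on $X$ there is a nef $\mathbb Q$-divisor $D$ on $\overline M_{0,n}$ with $\iota^*D\sim_{\mathbb Q}\pi^*A$.*

**The idea.** Many quadruples in $N$ have constant cross-ratio. Thus $\gamma$ lies in a fibre of a product of forgetful maps, as in the constructions of [CT]. Every summand in a decomposition of $[\gamma]$ must keep these cross-ratios constant. We show that such a summand either embeds the affine plane $\mathbb F_q+\mathbb F_qt$ or degenerates almost all of its triangles (§4). By studying a random triangle, we show that summands of the second kind cannot add up to $[\gamma]$ (§3). Sections 5 and 6 turn this into statements about divisors.

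## 2. Circles and degree functions

For a field extension $K'/k'$, a *$k'$-circle* is a $\mathrm{PGL}_2(K')$-translate of $\mathbb P^1(k')$ in $\mathbb P^1(K')$. Three distinct points lie on exactly one $k'$-circle. Four distinct points lie on one exactly when their cross-ratio is in $k'$. The circles through $\infty$ are the affine $k'$-lines in $K'$, with $\infty$ added.

Let $\mathbb F=\mathbb F_q$ with $q\geq3$, and let $V=\mathbb F+\mathbb Ft$. Lines and circles in $N$ are always taken over $\mathbb F$. We write $\overline{ab}$ for the line through distinct points $a,b\in V$.

For distinct lines $\ell_0=b+\mathbb Fu$ and $\ell=b+\mathbb Fv$ in $V$, put

$$\Pi(\ell_0,\ell)=\Big\{b+\frac1{\xi/u+\zeta/v}:(\xi,\zeta)\in\mathbb F^2\Big\}\subset N.$$

We regard this set as an affine plane with coordinates $(\xi,\zeta)$. Its origin is $\infty$, and its punctured axes are $\ell_0\setminus\{b\}$ and $\ell\setminus\{b\}$. **Each line of $\Pi(\ell_0,\ell)$, together with $b$, is a circle contained in $N$.**

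The set $N$ is the union of the circles through three points of $V\cup\{\infty\}$. Indeed, that union equals the union of the planes $\Pi$. Given $f_2/f_1\notin V$, regard $f_i$ as a binary form of degree $i$, and choose independent linear forms $u,v$ with $f_1\mid f_2-uv$. Then $f_2/f_1=b+uv/f_1$ lies in one of these planes.

**Definition.** A map $\chi:N\to\mathbb P^1(K')$ is *admissible* over $k'$ if $\chi(\infty)=\infty$ and every circle contained in $N$ is mapped into a $k'$-circle. Here $K'/k'$ is any field extension, of any characteristic. Put

$$Y=\{x\in V:\chi x\neq\infty\}.$$

For each line $\ell\subset V$, the set $\chi(\ell\cap Y)$ is *collinear*, meaning that it lies on an affine $k'$-line. A triple in $Y^3$ is *nondegenerate* if its image is not collinear. We call $\chi$:

- *$\eta$-flat* if it has at most $\eta q^6$ nondegenerate triples;
- an *embedding* if $Y=V$ and every non-collinear triple is nondegenerate.

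**Definition.** A *degree function* for $\chi$ is a function $d$ from the subsets of $V$ to $\mathbb R_{\geq0}$ such that:

- **(D1)** $d(S)=0$ if $S\not\subset Y$ or $\chi(S)$ is collinear.
- **(D2)** $d(S)\le d(T)$ if $S,T\subset Y$ and $\chi(S)$ lies in the affine $k'$-span of $\chi(T)$.
- **(D3)** $d(S\cup T)+d(S\cap T)\le d(S)+d(T)$ if $S,T\subset Y$ and $|\chi(S\cap T)|\geq2$.

The degree functions form a rational polyhedral cone $\mathcal C(\chi)$. It depends only on $Y$ and on which subsets of $Y$ have affinely independent images. So for fixed $q$ only finitely many such cones occur. Define

$$e(S)=\begin{cases}0&\text{if }S\subset V\text{ is collinear},\\1&\text{otherwise.}\end{cases}$$

In §5, degree functions will record degrees of $\psi$-classes, and $e$ will correspond to $\gamma$.

**Lemma 1.** *Let $d\in\mathcal C(\chi)$, and define the gain $\Delta(z;S)=\max\{0,d(S\cup\{z\})-d(S)\}$.*

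*(i) If $x,x'\in S$ and $\chi x\neq\chi x'$, then $\Delta(z;S)\le d\{x,x',z\}$.*

*(ii) $\sum_{z\in S}\Delta(z;S\setminus\{z\})\le3d(S)$.*

*Proof.* The gain is zero unless $S\cup\{z\}\subset Y$, so (i) follows from (D3).

For (ii) we may assume $d(S)>0$. Write $S=\{x,x',z_1,\dots,z_r\}$ with $\chi x\ne\chi x'$, and put $S_i=\{x,x',z_1,\dots,z_i\}$. By (D3), the gain of $z_i$ is at most $d(S_i)-d(S_{i-1})$. These bounds sum to $d(S)$. Each of the two remaining gains is at most $d(S)$. ∎

We use the standard second-moment count in $\mathbb F^2$. Each point lies on $q+1$ lines and each pair of points on one. Hence, for $E\subset\mathbb F^2$,

$$\sum_{\ell}\Big(\frac{|E\cap\ell|}q-\frac{|E|}{q^2}\Big)^2=\frac{|E|}q-\frac{|E|^2}{q^3}\le\frac{|E|}q.\tag{1}$$

In particular, at most $q^3/|E|$ lines miss $E$.

For a nondegenerate triple $(a,b,c)$, put

$$R(c,b)=\{x\in\overline{bc}\cap Y:\chi x\neq\chi b\}.$$

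This set depends on $c$ only through the line $\overline{bc}$. It consists of the points $x\in\overline{bc}$ for which $(a,b,x)$ is nondegenerate. By (D2), $d\{a,b,x\}$ is the same for all of them.

**Lemma 2.** *Let $(a,b,c_0)$ be nondegenerate, and suppose that $|R(c_0,b)|\geq\epsilon q$ and $|\overline{ab}\setminus Y|\geq\epsilon q$. Choose $c$ uniformly in $R(c_0,b)$. Then choose $h$ uniformly among the other $q-2$ points of the circle through $a,b,c$. We have*

$$\Pr\big(\chi h\notin\{\chi b,\chi c\}\big)\le\frac1{\epsilon^3(q-2)}.$$

*Proof.* Let $\Lambda$ be the $k'$-circle through $\chi b,\chi c_0,\infty$. Let $E$ be the set of points of $\Pi=\Pi(\overline{ab},\overline{bc_0})$ not mapped into $\Lambda$.

For $x\in\overline{ab}\setminus Y$ and $x'\in R(c_0,b)$, the images of $b,x,x'$ are three distinct points of $\Lambda$. So the line of $\Pi$ through $x,x'$ misses $E$. This gives at least $\epsilon^2q^2$ distinct lines missing $E$. By (1), $|E|\le q/\epsilon^2$.

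The $k'$-circle through $\chi a,\chi b,\chi c$ contains $\chi h$ and meets $\Lambda$ only in $\chi b$ and $\chi c$. So $\chi h\notin\{\chi b,\chi c\}$ forces $h\in E$. Distinct choices of $c$ give distinct lines of $\Pi$ through $a$. Therefore $h$ is uniform on a set of at least $\epsilon q(q-2)$ points of $\Pi$. ∎

## 3. Flat maps cannot produce $e$

**Proposition 3.** *There is $\eta>0$ such that, for all large $q$, the function $e$ is not a finite sum of degree functions of $\eta$-flat admissible maps.*

*Proof.* Suppose otherwise. Then along a sequence $q\to\infty$ we have

$$e=\sum_\alpha d_\alpha,\qquad d_\alpha\in\mathcal C(\chi_\alpha),\tag{2}$$

where every $\chi_\alpha$ is $\eta_q$-flat and $\eta_q\to0$. All limits refer to this sequence, with the other parameters fixed.

Choose an ordered non-collinear triple $(a,b,c)$ in $V$ uniformly. Then choose $\alpha$ with probability $d_\alpha\{a,b,c\}$; these numbers sum to $1$ by (2). Write $\chi=\chi_\alpha$ and $Y=Y_\alpha$. The symbols $\Pr$ and $\mathbb E$ refer to this distribution.

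The distribution is symmetric in $a,b,c$, and the triple is almost surely nondegenerate. Moreover,

$$\text{given }\alpha,\ a,\ b\text{ and }\overline{bc},\text{ the point }c\text{ is uniform in }R(c,b).\tag{3}$$

Let $B\subset Y$ be the fibre of $\chi|_V$ containing $b$, and put

$$y=|Y|/q^2,\qquad\beta=|B|/q^2,\qquad\rho=|Y\cap\overline{ab}|/q.$$

**Step 1: one fibre rarely fills a side.** We claim that, for $1\le m<q/2$,

$$\Pr(|Y\cap\overline{ab}|\le m)\le m/q,\qquad\Pr(|B\cap\overline{ab}|\geq q-m)\le m/q.\tag{4}$$

Condition on $\ell=\overline{ab}$ and on $c$. Let $F_{\alpha i}$ be the fibres of $\chi_\alpha$ on $Y_\alpha\cap\ell$, and put $\omega_\alpha=d_\alpha((Y_\alpha\cap\ell)\cup\{c\})$. For $T\subset\ell$ with $|T|\geq2$, properties (D1) and (D2) give

$$d_\alpha(T\cup\{c\})=\omega_\alpha\Big(\mathbf 1[T\subset Y_\alpha]-\sum_i\mathbf 1[T\subset F_{\alpha i}]\Big).$$

The sum over $\alpha$ is $1$. Any function on subsets of $\ell$ that vanishes on sets of size at most one is a linear combination of the functions $\mathbf 1[T\subset\,\cdot\,]$ with $|T|\geq2$. Hence, whenever $f(0)=f(1)=0$,

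$$\sum_\alpha\omega_\alpha\Big(f(|Y_\alpha\cap\ell|)-\sum_if(|F_{\alpha i}|)\Big)=f(q).\tag{5}$$

The conditional probability of $(\alpha,a,b)$ is $\omega_\alpha/(q(q-1))$ if $a,b$ lie in different sets $F_{\alpha i}$, and is zero otherwise. We apply (5) to two superadditive functions, so that all the brackets are nonnegative.

First take $f(r)=r(\min(r,m)-1)$. If $|Y_\alpha\cap\ell|\le m$, the bracket counts the ordered pairs in different fibres. So the first probability in (4) is at most $(m-1)/(q-1)\le m/q$.

Next take $f(r)=\max(0,r-q+m)$. If some fibre $F$ has at least $q-m$ points, it is the only one, and the bracket equals $|(Y_\alpha\cap\ell)\setminus F|$. The number of pairs $(a,b)$ with $b\in F$ and $a$ in another fibre is at most $q-1$ times this. Since $f(q)=m$, the second bound follows.

**Step 2: some side lies almost entirely in $Y$.** Fix $0<\epsilon<1/4$. Call $\overline{ab}$ *full* if $|\overline{ab}\setminus Y|<\epsilon q$. Call $a$ *mobile along* $\overline{ab}$ if $|R(a,b)|\geq\epsilon q$. Use the same terms for the other sides and vertices.

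Apply (4) with $m=2\epsilon q$. Outside an event of probability $18\epsilon$:

- every side has a mobile endpoint;
- every full side has two mobile endpoints.

Choose $h$ uniformly among the other points of the circle through $a,b,c$. By (3) and Lemma 2, outside a further event of probability $o(1)$, the following holds for all six orderings of the vertices:

- if $c$ is mobile along $\overline{bc}$ and $\overline{ab}$ is not full, then $\chi h\in\{\chi b,\chi c\}$.

Suppose all three statements hold. The point $\chi h$ equals the image of at most one vertex, so we may relabel to have $\chi h\notin\{\chi b,\chi c\}$. After possibly swapping $b$ and $c$, the vertex $c$ is mobile along $\overline{bc}$. Then $\overline{ab}$ is full, and so both $a$ and $b$ are mobile along it.

Thus, with probability at least $1-18\epsilon-o(1)$, *some side is full and every vertex is mobile along some side*. As $\epsilon$ is arbitrary, the largest density of $Y$ on a side tends to $1$ in probability.

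**Step 3: a random line through a vertex is typical.** Let $\ell$ be a uniformly random line through $a$. Put $y'=|Y\cap\ell|/q$ and $\beta'=|B\cap\ell|/q$. We claim that

$$y'-y\to0,\qquad\beta'-\beta\to0\qquad\text{in probability.}\tag{6}$$

Condition on $\alpha,b,c,\overline{ab}$, and suppose $a$ is mobile along $\overline{ab}$. The sets $Y$ and $B$ are now fixed, and $a$ is uniform on at least $\epsilon q$ points of $\overline{ab}$. So $\ell=\overline{ab}$ has probability $1/(q+1)$, and any other line has probability at most $1/(\epsilon q(q+1))$.

By (1), both differences in (6) have conditional mean square at most $(1+1/\epsilon)/(q+1)$. The same argument applies if $a$ is mobile along $\overline{ac}$. Step 2 now gives (6).

**Step 4: moment bounds.** We claim that, for fixed $j\geq1$,

$$\mathbb E\,y^j\le\frac9j+o(1),\qquad\mathbb E\,\beta^j\le\binom{j+3}2^{-1}+o(1).\tag{7}$$

Here and in Step 5 we sum inequalities over $\alpha$ and average over uniformly chosen points. A collinear triple has $d_\alpha=0$, and occurs with probability $O(1/q)$. So averages weighted by the value of $d_\alpha$ on a triple agree with $\mathbb E$ up to a factor $1+o(1)$.

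For $r$ independent uniform points, the average of $\sum_\alpha\Delta_\alpha(z_r;\{z_1,\dots,z_{r-1}\})$ is at most $3/r$. This follows from symmetry, Lemma 1(ii) and (2), since a repeated point has gain zero.

Take $x_1,\dots,x_j,a,b,c$ independent and uniform, and put $T=\{x_1,\dots,x_j\}$. If $T\subset Y_\alpha$ and $\chi_\alpha(T)$ is collinear, then (D1) and (D2) give

$$d_\alpha\{a,b,c\}\le\Delta_\alpha(a;T)+\Delta_\alpha(b;T\cup\{a\})+\Delta_\alpha(c;T\cup\{a,b\}).$$

For each $\alpha$, flatness shows that this condition on $T$ has probability at least $(|Y_\alpha|/q^2)^j-\binom j3\eta_q$. Summing and averaging gives the first bound in (7).

For the second, take $j+3$ independent uniform points. For each unordered pair of positions, consider the event that the other $j+1$ points have a common image under $\chi_\alpha$. These events are disjoint when the whole image is non-collinear. Weight each event by the value of $d_\alpha$ on the whole set, sum over $\alpha$, and average. By (D2), each contributes $(1+o(1))\mathbb E\,\beta^j$. By (2), the total is at most $1$.

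**Step 5: the contradiction.** Fix $j\geq2$. Choose a uniform line, independent uniform points $x_1,\dots,x_j$ on it, and independent uniform points $w,z\in V$. Put $S=\{x_1,\dots,x_j,w\}$. Since $e(S\cup\{z\})\geq e(S)$, equation (2) and (D1) give

$$\sum_\alpha d_\alpha(S)\,\mathbf 1[z\notin Y_\alpha]\le\sum_\alpha\Delta_\alpha(z;S).\tag{8}$$

If all $x_i$ lie in $Y_\alpha$, then $d_\alpha(S)\geq d_\alpha\{x_1,x_2,w\}$. So the average of the left side of (8) is at least $\mathbb E[\rho^{j-2}(1-y)]-o(1)$.

On the right, $\Delta_\alpha(z;S)$ vanishes unless all $x_i$ lie in $Y_\alpha$ and some $\chi_\alpha x_i\neq\chi_\alpha w$. Apply Lemma 1(i) with the first such $i$:

$$\Delta_\alpha(z;S)\le\sum_{i=1}^jd_\alpha\{x_i,w,z\}\prod_{r<i}\mathbf 1[\chi_\alpha x_r=\chi_\alpha w]\prod_{r>i}\mathbf 1[x_r\in Y_\alpha].$$

In the $i$-th term regard $(x_i,w,z)$ as $(a,b,c)$. The other $x_r$ lie on a uniform line through $a$. So this term, summed over $\alpha$, has average $\mathbb E[(\beta')^{i-1}(y')^{j-i}]+o(1)$.

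By (6), (7) and $\beta\le y\le1$, for $1\le I<j$ we obtain

$$\mathbb E[\rho^{j-2}(1-y)]\le\sum_{i=0}^{j-1}\mathbb E[\beta^iy^{j-1-i}]+o(1)\le\frac{9I}{j-1}+\frac2{I+2}+o(1).\tag{9}$$

Here we split the sum at $i=I$ and used $\sum_{i\geq I}\binom{i+3}2^{-1}=2/(I+2)$.

On the other hand, Step 2, the symmetry of the three sides, and (7) give

$$3\,\mathbb E[\rho^{j-2}(1-y)]\geq\mathbb E[1-y]-o(1)\geq\frac{1-\mathbb E\,y^{18}}{18}-o(1)\geq\frac1{36}-o(1).$$

Take $I=10^3$ and $j=10^7$. The bound in (9) is then less than $0.003+o(1)$, whereas $1/108>0.009$. This is a contradiction. ∎

## 4. Non-flat maps are embeddings

**Lemma 4.** *Suppose $Y=V$ and $\chi$ is injective or constant on each line of $V$. Then for every $S\subset V$, the affine span of $S$ is mapped into the affine $k'$-span of $\chi(S)$.*

*Proof.* The preimage in $V$ of an affine $k'$-subspace contains the line through any two of its points. Since $q\geq3$, it is empty or an affine subspace. ∎

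**Proposition 5.** *Fix $\eta>0$. For all large $q$, every admissible map that is not $\eta$-flat is an embedding.*

*Proof.* Consider a sequence of admissible maps with $q\to\infty$, each having more than $\eta q^6$ nondegenerate triples. Put $y=|Y|/q^2$, so that $y^3>\eta$. "With high probability" means with probability tending to $1$. In arguments by contradiction we pass to subsequences freely.

**Step 1: preimages of $k'$-lines have $o(q^2)$ points in $Y$, uniformly.** Suppose the preimage of a $k'$-line has at least $3\delta q^2$ points, for a fixed $\delta>0$. By (1), a set of at least $\delta q^2$ points is missed by only $O(q)$ lines. Only $O(q^5)$ triples have a side among those lines.

If some fibre in $Y$ has at least $\delta q^2$ points, choose a nondegenerate triple whose three sides all meet it. The sides of the image triangle are then concurrent, which is impossible.

Otherwise, split the preimage into two unions of fibres, each with at least $\delta q^2$ points. Choose a nondegenerate triple whose sides all meet both. Its image lies on the given $k'$-line, which is again impossible.

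In particular, all fibres in $Y$ have $o(q^2)$ points.

**Step 2: $y\to1$.** Suppose $1-y$ is bounded away from zero. Choose a nondegenerate triple $(a,b,c)$ uniformly. Its distribution is at most $1/\eta$ times the uniform distribution on $V^3$.

By (1) and Step 1, with high probability each side has $(1-y+o(1))q$ points outside $Y$, and all six sets $R(\cdot,\cdot)$ have $(y+o(1))q$ points. Given $a,b,\overline{bc}$, the point $c$ is uniform in $R(c,b)$, so Lemma 2 applies. It shows that a random point $h$ of the circle through $a,b,c$ satisfies, with high probability,

$$\chi h\in\{\chi b,\chi c\}\cap\{\chi a,\chi c\}\cap\{\chi a,\chi b\}.$$

But this intersection is empty.

**Step 3: $\chi$ is injective on $Y$ for large $q$.** Suppose $x\ne x'$ in $Y$ have the same image. Choose $u,v\in V$ independently and uniformly. The point $w=\overline{xu}\cap\overline{x'v}$ is uniform in $V$, up to an error $o(1)$ in total variation.

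So with high probability $u,v,w\in Y$ and $\chi w\neq\chi x$. Then $\chi u$ and $\chi v$ both lie on the $k'$-line through $\chi x$ and $\chi w$. But by Steps 1 and 2, the triple $(x,u,v)$ is nondegenerate with high probability.

**Step 4: $Y=V$ for large $q$.** Suppose $z\in V\setminus Y$. Make the following uniform choices:

- a point $b\neq z$ in $V$, which determines $\ell_0=\overline{zb}$;
- a second line $\ell$ through $b$;
- independent points $a,a'\in\ell_0$ and $h\in\Pi(\ell_0,\ell)$.

In the plane $\Pi(\ell_0,\ell)$, project $z,a,a'$ from $h$ to the axis $\ell$. With high probability this gives three distinct points $z',c,c'$ of $\ell\setminus\{b\}$. Each is nearly uniform in $V$ given $a,a',b$.

By Steps 1–3, with high probability $z'\in Y$, and both $(a,b,c)$ and $(a',b,c')$ are nondegenerate. The circle through $b,z,z'$ contains $h$, so $\chi h$ lies on the $k'$-circle through $\chi b,\chi z',\infty$. That circle also contains $\chi c$ and $\chi c'$. As in Lemma 2,

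$$\chi h\in\{\chi b,\chi c\}\cap\{\chi b,\chi c'\}=\{\chi b\}.$$

Up to $o(1)$, the distribution of $(a,b,c,h)$ can be described as follows. The points $a,b$ are independent and uniform on a uniform line through $z$, the point $c$ is uniform in $V$, and $h$ is uniform on the circle through $a,b,c$. This is symmetric in $a$ and $b$. Hence also $\chi h=\chi a$ with high probability, contradicting Step 3.

Finally, Lemma 4 applies. If a non-collinear triple had collinear image, then $\chi(V)$ would be collinear. So $\chi$ is an embedding. ∎

Put $\|d\|=\sum_Sd(S)$, which is a linear form in $d$.

**Corollary 6.** *There is $q_0$ such that, for every $q\geq q_0$, there is a rational linear form $\Phi$ on the space of functions on subsets of $V$ with the following properties. First, $\Phi(e)=0$. Second, for every admissible $\chi$ and every $d\in\mathcal C(\chi)$,*

$$\Phi(d)=0\ \text{ if }\chi\text{ is an embedding},\qquad\Phi(d)\geq\|d\|\ \text{ otherwise.}$$

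*Proof.* The sum of the cones $\mathcal C(\chi)$ over all non-embeddings is a rational polyhedral cone. By Propositions 3 and 5, it does not contain $e$. So some rational form $\Phi_1$ is nonnegative on it and has $\Phi_1(e)=-\|e\|$. Put $\Phi=\Phi_1+\|\cdot\|$.

For an embedding, Lemma 4, (D1) and (D2) show that every degree function is a multiple of $e$. ∎

## 5. Divisors in genus zero

### A criterion for nefness

In this subsection $k$ is any algebraically closed field, and $N$ serves only as a set of labels.

For $S\subset V$ with $|S|\geq3$, let $\psi_S$ be the pullback to $\overline M_{0,N}$ of $\psi_\infty$ on $\overline M_{0,S\cup\{\infty\}}$. Put $\psi_S=0$ if $|S|\le2$. By [Ka], $\psi_S$ is the pullback of $\mathcal O(1)$ under a morphism to $\mathbb P(k^S/k)$. This morphism forgets the other markings, stabilizes, contracts onto the component carrying $\infty$, and records the positions of $S$ on the resulting affine line.

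For a rational linear form $\Psi(d)=\sum_S\Psi_Sd(S)$, put $D_\Psi=\sum_S\Psi_S\psi_S$.

Let $\phi:\overline M_{0,N}\to\prod_Q\overline M_{0,Q}$ be the product of the forgetful maps, where $Q$ runs over the four-element subsets of circles contained in $N$. Put $L=\phi^*\mathcal O(1,\dots,1)$. This class is nef.

Let $Z\subset\overline M_{0,N}$ be an irreducible closed subvariety, and put $K'=k(Z)$ and $k'=k(\phi(Z))$. For each component $v$ of the stable curve over the generic point of $Z$, contraction onto $v$ gives a map

$$\chi_v:N\to\mathbb P^1(K').$$

Choose the coordinate so that $\chi_v(\infty)=\infty$. If $\chi_v$ is injective on some $Q$, the cross-ratio of $\chi_v(Q)$ is a coordinate of $\phi$, and so lies in $k'$. Thus $\chi_v$ is admissible over $k'$.

Below, $\Gamma$ ranges over the irreducible curves in $Z$ that meet a dense open subset, which we shrink finitely many times. Implied constants do not depend on $\Gamma$.

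For a nonzero finite-dimensional $k$-subspace $U\subset K'$, put

$$\deg_\Gamma U=-\sum_x\min_{u\in U}\operatorname{ord}_x(u|_\Gamma),$$

summed over the points $x$ of the normalization of $\Gamma$. Put $\deg_\Gamma0=0$. Then

$$U\subset k'U'\quad\Longrightarrow\quad\deg_\Gamma U\le\deg_\Gamma U'+O(L\cdot\Gamma).\tag{10}$$

Indeed, $U\subset U''U'$, where $U''$ is spanned by ratios $s_i/s_0$ of sections of some $mL$. Degrees add under products, and $\deg_\Gamma U''\le mL\cdot\Gamma$.

For $S\subset Y_v$, let $U_S$ be the $k$-span of the differences of elements of $\chi_v(S)$, and put $d_{v,\Gamma}(S)=\deg_\Gamma U_S$. For $S\not\subset Y_v$, put $d_{v,\Gamma}(S)=0$.

If $|S|\geq2$, exactly one $v$ has $S\subset Y_v$ and $|\chi_v(S)|\geq2$. It is the component seen by Kapranov's morphism. Therefore

$$\psi_S\cdot\Gamma=\sum_vd_{v,\Gamma}(S).\tag{11}$$

**Lemma 7.** *(i) If $\Psi\geq0$ on $\mathcal C(\chi_v)$, then*

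$$\Psi(d_{v,\Gamma})\geq-O(L\cdot\Gamma).\tag{12}$$

*(ii) If (12) holds for all $Z$ and $v$, then $D_\Psi+ML$ is nef for large $M$.*

*Proof.* (i) The function $d_{v,\Gamma}$ is nonnegative. By (10), it satisfies (D1) and (D2) up to $O(L\cdot\Gamma)$. It satisfies (D3) exactly: in that situation $U_{S\cup T}=U_S+U_T$ and $0\neq U_{S\cap T}\subset U_S\cap U_T$, which gives the inequality at each point $x$. By Farkas' lemma, $\Psi\ge 0$ is a nonnegative combination of the inequalities defining $\mathcal C(\chi_v)$. This proves (12).

(ii) By (11), each $Z$ has a proper closed subset and a constant $M$ such that $D_\Psi+ML$ is nonnegative on all curves in $Z$ not contained in that subset. Since $L$ is nef, we may increase $M$ freely. Apply Noetherian induction. ∎

### The curve $\gamma$

Along $\gamma$, the cross-ratios defining $\phi$ are constant. The differences of elements of $S\subset V$ span $\langle1,t\rangle$ exactly when $S$ is non-collinear. Hence

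$$L\cdot\gamma=0,\qquad\psi_S\cdot\gamma=e(S).\tag{13}$$

Put $\Phi_1=\Phi-\|\cdot\|$. Then $D_{\Phi_1}\cdot\gamma=-\|e\|<0$, while $\Phi_1\geq0$ on $\mathcal C(\chi)$ for every non-embedding $\chi$.

**Proof of Theorem B.** Suppose $[\gamma]=\sum m_i[\Gamma_i]$ with $m_i>0$, where each irreducible curve $\Gamma_i$ lies in a stratum of dimension less than $q^2-2$. Since $L$ is nef, $L\cdot\Gamma_i=0$.

Take $Z=\Gamma_i$. Each component $v$ has at most $q^2$ special points. An embedding takes at least $q^2+1$ values, so $\chi_v$ is not an embedding. Lemma 7(i) and (11) give $D_{\Phi_1}\cdot\Gamma_i\geq0$ for all $i$, a contradiction. ∎

We use the fundamental theorem of projective geometry in the following form. Let $F$ and $k'$ be fields. An injective map $\mathbb P^2(F)\to\mathbb P^2(k')$ that preserves collinearity and non-collinearity is induced by a field embedding $F\to k'$, followed by a projective transformation.

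**Proposition 8.** *Let $q\geq\max(q_0,p^3)$ be a power of $p$. For large $M$, the class $D_{\Phi_1}+ML$ is nef on $\overline M_{0,N}$ over $\mathbb C$, and has negative degree on $\gamma$ in characteristic $p$.*

*Proof.* Since $[\mathbb F_q:\mathbb F_p]\geq3$, some line of $\mathbb P^2(\mathbb F_q)$ has no $\mathbb F_p$-point. So the affine plane $V$ contains a copy of $\mathbb P^2(\mathbb F_p)$.

By Lemma 4, an embedding maps $V$ into an affine $k'$-plane. The fundamental theorem then forces $\operatorname{char}k'=p$. So over $\mathbb C$ no $\chi_v$ is an embedding. Apply Lemma 7 and (13). ∎

### Proof of Theorem C

Now $k$ has characteristic $p$. Let $V_3=\mathbb F+\mathbb Ft+\mathbb Ft'$, with $t,t'$ independent variables. Let $N_3\subset\mathbb P^1(\mathbb F(t,t'))$ be the union of the circles through three points of $V_3\cup\{\infty\}$. The definitions of admissible maps, degree functions, $\psi_S$ and $L$, as well as Lemmas 4 and 7, apply verbatim to $(V_3,N_3)$.

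Each affine plane $G\subset V_3$ has the form $x+u(\mathbb F+\mathbb F\tau)$ with $\tau$ transcendental. The map $f(t)\mapsto x+uf(\tau)$ embeds $N$ in $N_3$, preserves circles, and takes $V$ to $G$. Admissible maps and degree functions restrict along it. So Corollary 6 gives a form $\Phi_G$ that is nonnegative on every $\mathcal C(\chi)$. It satisfies $\Phi_G(d)\geq d(G)$ unless $\chi$ is an embedding on $G$.

View $V_3$ as the space of $\mathbb F$-linear forms on $\mathbb P^2$. Its two-dimensional linear subspaces $P$ correspond to the $\mathbb F$-points of $\mathbb P^2$, and so to the exceptional curves $E_P\subset X$. Let $H$ be the class of a line.

The points of $N_3$ define a rational map $X\dashrightarrow\overline M_{0,N_3}$. Resolve it to obtain $\pi:\widetilde X\to X$ and $\iota:\widetilde X\to\overline M_{0,N_3}$. Then $\iota^*L=0$. By Kapranov's description, $\iota^*\psi_S$ equals:

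- $\pi^*H$ if $S$ affinely spans $V_3$;
- $\pi^*(H-E_P)$ if $S$ affinely spans a plane parallel to $P$;
- $0$ if $S$ is collinear.

Since $\Phi(e)=0$, it follows that $\iota^*D_{\Phi_G}=0$.

Write the given nef class as $A=mH+\sum_Pm_P(H-E_P)$. Then $m_P=A\cdot E_P\geq0$. Put

$$\Psi_A(d)=m\,d(V_3)+\sum_Pm_P\,d(P),\qquad\Psi=\Psi_A+|m|\sum_G\Phi_G.$$

Then $\iota^*(D_\Psi+ML)=\pi^*A$ for every $M$. By Lemma 7, it remains to check (12) for each $\chi=\chi_v$. In the first three cases below we show that $\Psi\geq0$ on $\mathcal C(\chi)$.

*Case 1: $Y\neq V_3$, or $\chi(V_3)$ is collinear.* Here $d(V_3)=0$, so $\Psi(d)\geq0$.

*Case 2: $Y=V_3$, and $\chi$ is neither injective nor constant on some line $\ell$.* Then $\chi$ is not an embedding on any plane $G\supset\ell$. These planes cover $V_3$. By (D3),

$$d(V_3)\le\sum_{G\supset\ell}d(G)\le\sum_G\Phi_G(d),$$

so $\Psi(d)\geq0$.

In the remaining cases Lemma 4 applies. The image of any affine basis of $V_3$ has the same affine span as $\chi(V_3)$. This span therefore has dimension $2$ or $3$.

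*Case 3: the span has dimension $2$.* Let $\mathcal Z$ be the set of $P$ such that $\chi(P)$ is collinear. Then $d(P)=0$ for $P\in\mathcal Z$, and $d(P)=d(V_3)$ otherwise.

The points of $\mathbb P^2$ corresponding to $\mathcal Z$ are collinear. If not, some basis $x_1,x_2,x_3$ of $V_3$ would have all three coordinate planes in $\mathcal Z$. The vectors $\chi x_i-\chi0$ would be pairwise dependent, and $\chi(V_3)$ would be collinear.

So $H-\sum_{P\in\mathcal Z}E_P$ is effective, and

$$\Psi(d)\ge\Psi_A(d)=d(V_3)\;A\cdot\Big(H-\sum_{P\in\mathcal Z}E_P\Big)\geq0.$$

*Case 4: the span has dimension $3$.* Now $\chi$ takes affine bases to affine bases. Apply the fundamental theorem to the induced map from lines through $0$ to lines through $\chi0$. It gives $\sigma\in\operatorname{Aut}\mathbb F$ and a $\sigma$-semilinear injection $\theta:V_3\to K'$ such that

$$k'\theta(S)=k'U_S\qquad\text{for every linear subspace }S\subset V_3.$$

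Shrink the open subset of $Z$ so that every $\theta(x)$ with $x\ne0$ is a unit on it. Then $(\theta(1):\theta(t):\theta(t'))$ defines a morphism $j$ from the normalization of $\Gamma$ to $X$. Let $\sigma$ act on $V_3$ through the coefficients. Applying (10) in both directions gives

$$d_{v,\Gamma}(V_3)=\deg j^*H+O(L\cdot\Gamma),\qquad d_{v,\Gamma}(P)=\deg j^*(H-E_{\sigma P})+O(L\cdot\Gamma).$$

The class $mH+\sum_Pm_P(H-E_{\sigma P})$ is nef, because $\sigma$ extends to an automorphism of $k$. So (12) holds for $\Psi_A$. It holds for each $\Phi_G$ by Lemma 7(i), and hence for $\Psi$. ∎

## 6. Arbitrary genus

Fedorchuk and Mellit [FM] showed that every F-nef class in genus zero is the pullback of a symmetric F-nef class. We adapt their construction, which uses supports modulo distinct primes, to nef classes and to every large number of markings.

**Proposition 9.** *Fix a marking set $R\sqcup\{\infty\}$ with $|R|\geq3$. For every large $W$ there is a map $\overline M_{0,R\cup\{\infty\}}\to\overline M_{0,W}$ over $\mathbb Z$, given by attaching fixed rational tails, with the following property. Over any algebraically closed field, every nef $\mathbb Q$-divisor class on the source is the pullback of an $S_W$-invariant nef class.*

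*Proof.* For a function $b$ on the subsets of a finite set $J$, with $b(\emptyset)=0$ and $b(I)=b(J\setminus I)$, put

$$D(b)=\sum_{j\in J}b(\{j\})\psi_j-\sum b(I)\delta_I\qquad\text{on }\overline M_{0,J},$$

where the second sum runs over the boundary divisors. We use the following standard facts; see [FM, §§2, 5] and [GKM, §1].

- Every class has this form, and the boundary classes span the Picard group.
- $D(b)=0$ for every *cut function* $b(I)=\sum_{i\in I,\,j\notin I}c_{ij}$, where $c_{ij}=c_{ji}$.
- Pullback under forgetting the markings outside $J'$ replaces $b$ by $I\mapsto b(I\cap J')$. A class whose function depends on at most three markings is zero.
- Pullback under an attaching map replaces each marking by the set of markings on its tail. The restriction of a class to a stratum is the sum of these pullbacks to its factors.
- The class $\kappa=\sum\psi_j-\sum\delta_I$ is ample.

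In particular, a class is nef if, on each factor of each stratum, it is nonnegative on curves meeting the interior.

Write the given nef class as $D(b_0)$, viewing $b_0$ as a function on subsets of $R$. Choose distinct primes $p_i$ for $i\in R$, and put $a_i=\prod_{j\neq i}p_j$. For $W>2\sum a_i$, attach a tail with $a_i$ markings at $i$, and a tail with the remaining markings at $\infty$.

For $x\in\mathbb Z$, put $\operatorname{supp}x=\{i:p_i\nmid x\}$. Let $T_{ij}(x)$ be $1$ if $\operatorname{supp}x$ meets $\{i,j\}$, and $0$ otherwise. Define the even periodic function

$$f(x)=b_0(\operatorname{supp}x)+M\sum_{i,j\in R}T_{ij}(x).$$

For $u:J\to\mathbb Z$ and $I\subset J$, write $u_I=\sum_{h\in I}u_h$.

**Claim.** *For large $M$, all $J$ with $|J|\le W$, and all $u$ with $u_J=0$, the class $D(I\mapsto f(u_I))$ is nonnegative on curves meeting $M_{0,J}$.*

By periodicity there are only finitely many cases. Put $J_i=\{h:p_i\nmid u_h\}$. After forgetting markings, we may assume $J=\bigcup J_i$ and $|J|\geq4$. No $J_i$ is a singleton, since $u_J=0$.

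The term $T_{ij}$ is pulled back from $\overline M_{0,J_i\cup J_j}$. There it equals $\kappa$ plus an effective boundary divisor, and it is zero if $|J_i\cup J_j|\le3$. There are two cases.

First suppose the nonempty $J_i$ are pairwise intersecting pairs. Since $|J|\geq4$, they have a common element $o$. The sets $\operatorname{supp}u_h$ for $h\neq o$ are then disjoint and nonempty. So the $b_0$-term is the pullback of $D(b_0)$ under an attaching map, and is nef.

Otherwise, we check that $M_{0,J}\to\prod M_{0,J_i\cup J_j}$ has finite fibres, where factors with at most three markings are points. This is clear if some $|J_i|\geq3$. If not, two of the sets are disjoint pairs, say $J_1$ and $J_2$. On a fibre we may fix the positions of their four points. Any pair meeting $J_1\cup J_2$ is then determined. A pair $\{z,z'\}$ disjoint from both satisfies $z'=\mu_1z=\mu_2z$, where $\mu_i$ is a prescribed nontrivial Möbius transformation with fixed points $J_i$. Since $\mu_1\neq\mu_2$, there are finitely many solutions.

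In this case the sum of the pullbacks of $\kappa$ is nef, and is big on every subvariety meeting $M_{0,J}$. By Kodaira's lemma and Noetherian induction, adding a large multiple of it makes any given class nonnegative on curves meeting $M_{0,J}$. This proves the claim.

On $\overline M_{0,W}$, put

$$m(I)=\min(|I|,W-|I|),\qquad b(I)=f(m(I))-M'm(I).$$

Consider a factor $\overline M_{0,J}$ of a stratum, where the tail at $h\in J$ carries $u_h$ markings.

If some $u_o\geq W/2$, the pullback of $m$ is the cut function of a star centred at $o$. The claim, with $u_o$ replaced by $u_o-W$, handles the other term.

If all $u_h<W/2$, then $2u/W$ is an interior point of the second hypersimplex. So there are symmetric weights $c_{hh'}>0$, for $h\ne h'$, with row sums $u_h$. Their cut function equals the pullback of $m$ on singletons, and is strictly smaller on the sets indexing boundary divisors. Thus $D(-m)$ restricts to a combination of all the boundary divisors with positive coefficients. For large $M'$, the restriction of $D(b)$ is an effective boundary divisor.

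Hence $D(b)$ is nef. Finally, $\operatorname{supp}\sum_{i\in I}a_i=I$ for $I\subset R$. Under our attaching map the terms $m$ and $T_{ij}$ pull back to zero classes. So $D(b)$ pulls back to $D(b_0)$. ∎

The *flag map* $\overline M_{0,g+n}/S_g\to\overline M_{g,n}$ attaches a fixed curve of arithmetic genus one at each of $g$ markings. By [GKM, Theorem 0.7], in characteristic $\neq2$ every nef class on its source is the pullback of a nef class on its target. Combining this with Proposition 9 gives:

> **(∗)** Fix $r\geq4$. For all large $g+n$ there is an attaching map $\overline M_{0,r}\to\overline M_{g,n}$ over $\mathbb Z$ along which every nef $\mathbb Q$-divisor class is the pullback of a nef class, provided $g=0$ or the characteristic is not $2$.

**Proof of Theorem A.** (a) Apply (∗) over $\mathbb C$ to the class of Proposition 8. We obtain a nef class on $\overline M_{g,n}$ over $\mathbb C$. It is a rational combination of $\lambda$, the $\psi_i$ and the boundary classes, since these span the rational Picard group.

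The pullback formulas for these classes do not depend on the characteristic. So over $k$ the same combination is negative on the image of $\gamma$. Add a small ample class and clear denominators. Degrees on F-curves are also independent of the characteristic, so the resulting class is positive on every F-curve over $k$.

(b) Choose a pencil of plane cubics over $\overline{\mathbb F}_p$ with nine distinct base points and only integral members. A general pencil will do, since the non-integral cubics have codimension two.

On the blow-up of the base points there are infinitely many classes $E$ with $E^2=K\cdot E=-1$. Each is effective by Riemann–Roch and has degree one on a fibre. So it is a section plus $r\geq0$ fibres, and $E^2=-1+2r$ forces $r=0$. Thus this surface has infinitely many $(-1)$-curves.

Take $q\geq q_0$ such that the base points are $\mathbb F_q$-rational. Then $X$ has infinitely many irreducible curves of negative self-intersection, so $\operatorname{Nef}(X)$ is not polyhedral.

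Let $\iota':\widetilde X\to\overline M_{g,n}$ be the composite of the maps in Theorem C and (∗). The cone

$$\{A\in N^1(X)_{\mathbb R}:\ \pi^*A\in\iota'^*\operatorname{Nef}(\overline M_{g,n})\}$$

lies in $\operatorname{Nef}(X)$ and contains all rational nef classes. If $\operatorname{Nef}(\overline M_{g,n})$ were polyhedral, this cone would be polyhedral, hence closed, hence equal to $\operatorname{Nef}(X)$. That is a contradiction.

(c) Totaro [To] constructed, for every prime $p$, a blow-up of $\mathbb P^1\times\mathbb P^1$ at twelve distinct $\overline{\mathbb F}_p$-points that carries a nef line bundle which is not semiample. Blowing up one more general point gives a blow-up of $\mathbb P^2$ at distinct $\overline{\mathbb F}_p$-points. So for suitable $q\geq q_0$, the surface $X$ has a birational morphism onto Totaro's surface.

Semiampleness is unaffected by extending the ground field and by birational pullback between smooth projective surfaces. Thus $X$ carries a nef divisor $A$ such that $\pi^*A$ is not semiample. By Theorem C and (∗), $\pi^*A$ is the pullback of a nef $\mathbb Q$-divisor on $\overline M_{g,n}$. No positive multiple of that divisor is semiample. ∎
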